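# Uniqueness and nondegeneracy of positive solutions of the Hamiltonian Schrödinger system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the positive decaying solution of $-\Delta u+u=v^p$, $-\Delta v+v=u^q$ in $\mathbb R^N$ is unique up to translation and nondegenerate. This holds in every dimension and in the whole superlinear subcritical range, including $\min(p,q)\le1$. The same comparison principle shows that every positive solution of a fully coupled, monotone, homogeneous Schrödinger system with equal frequencies is synchronized, for any number of components.

## 1. Introduction

Throughout, a *positive solution* is a classical solution on $\mathbb R^N$, $N\ge1$, whose components are positive and tend to $0$ at infinity. We study

$$-\Delta u+u=v^p,\qquad -\Delta v+v=u^q, \tag{1}$$

where

$$p,q>0,\qquad pq>1,\qquad \frac1{p+1}+\frac1{q+1}>\frac{N-2}{N}. \tag{2}$$

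### Previous results

Existence, decay and symmetry were studied by de Figueiredo–Yang [10] and Busca–Sirakov [4]. Bonheure, Moreira dos Santos and Ramos [2] proved that a positive ground state exists under (2).

If $p=q$, then $u=v$, and uniqueness is Kwong's theorem [14]. For $p\ne q$, the survey [3, Section 7] records that no uniqueness result was known, and names this as an obstacle to extending the scalar theory of concentrating solutions.

The closest results concern other settings:

- An, Chern and Shi [1] prove uniqueness for cooperative variational systems in dimension one.
- For the scale-invariant Lane–Emden system, which lacks the terms $+u$ and $+v$, see Dalmasso [9] for uniqueness in balls and Frank–Kim–Pistoia [11] for nondegeneracy in the critical case.
- Chen and Wang [7] recently proved uniqueness and nondegeneracy for the quadratic Schrödinger system, whose nonlinearities are $vw$ and $v^2/2$.

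To my knowledge, uniqueness and nondegeneracy for (1) with $N\geq 2$ and general $p\neq q$ have remained open, even for ground states.

### New results

**Theorem 1.** *Assume (2).*

*(i) System (1) has at most one positive solution up to translation. By [2], it therefore has exactly one.*

*(ii) If $(u,v)$ is this solution, every bounded classical solution of*

$$-\Delta\xi+\xi=pv^{p-1}\eta,\qquad -\Delta\eta+\eta=qu^{q-1}\xi \tag{3}$$

*is a linear combination of the pairs $(\partial_ju,\partial_jv)$, $1\le j\le N$.*

The second result concerns systems

$$-\Delta u_i+u_i=f_i(u_1,\dots,u_K),\qquad i=1,\dots,K, \tag{4}$$

under the following assumption.

**(C)** Each $f_i$ is smooth and positive on $(0,\infty)^K$, and $\partial_jf_i\ge0$ for all $i,j$. The directed graph with an edge $i\to j$ whenever $\partial_jf_i>0$ everywhere is strongly connected.

**Theorem 2.** *Assume (C), and let every $f_i$ be homogeneous of degree $\nu>1$, with $(N-2)\nu<N+2$. Let $w$ be the positive radial solution of $-\Delta w+w=w^\nu$. Then the positive solutions of (4) are exactly*

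$$u_i=c_i\,w(\cdot-x_0),\qquad x_0\in\mathbb R^N,\quad c\in(0,\infty)^K,\quad f(c)=c.$$

For the cubic system $f_i=u_i\sum_ja_{ij}u_j^2$ with $K=2$, this is Sirakov's conjecture. It was proved by Wei–Yao [17] for strong coupling and by Chen–Liu–Wei–Yang [6] for weak coupling. Byeon, Heo and Wang [5] describe the case $K\ge3$ as largely open. They prove synchronization, on general domains, when $(a_{ij})$ is symmetric, nonnegative and has exactly one positive eigenvalue.

On $\mathbb R^N$, Theorem 2 covers every nonnegative irreducible matrix, symmetric or not. It also classifies the positive solutions of the attractive $K$-wise system of Giaretto and Soave [12] with equal frequencies.

### Method

Our method has a parallel in the device behind the existence theory in [12, Lemma 4.3]. There each component is varied by its own multiplicative factor. The resulting interaction matrix has off-diagonal entries of one sign and row sums fixed by homogeneity, and it is controlled through diagonal dominance.

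Our argument is pointwise. The logarithmic derivatives $-u_i'/u_i$ satisfy a system whose interaction matrix has the same two properties. We examine an extremal component at the first point of contact with a dilated solution. This proves Theorem 2.

System (1) is not homogeneous, and the necessary dominance becomes the statement that $v^p/u$ and $u^q/v$ are strictly decreasing. Proving this (Proposition 7) is the main step.

## 2. Tools

Put $k=N-1$. Let $G$ be the Green function of $1-\Delta$, and write $Tf=G*f$. We use the following standard facts.

**(G1)** $G$ is positive, radial and strictly decreasing, and $\int G=1$. For $0\le\gamma<1$ we have $\int Ge^{\gamma|x|}<\infty$ and $\int Ge^{\gamma x_1}=(1-\gamma^2)^{-1}$. The last integral is infinite for $\gamma\ge1$.

**(G2)** Let $\Gamma(x)=(1+|x|)^{-k/2}e^{-|x|}$. Then $G\asymp\Gamma$ for $|x|\ge1$. Hence $Tf\ge c\Gamma$ if $f$ is bounded, continuous and positive. Also $|Tf|\le C\Gamma$ if $f=O(e^{-\gamma|x|})$ with $\gamma>1$.

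**(G3)** If $w$ and $f=(1-\Delta)w$ are bounded, then $w=Tf$.

For an open half-space $H$, let $\bar x$ be the reflection of $x$ in $\partial H$, and let $\bar f(x)=f(\bar x)$. If $\bar f=-f$, then on $H$

$$Tf(x)=T_Hf(x):=\int_H\big[G(x-x')-G(x-\bar x')\big]f(x')\,dx'.$$

The kernel of $T_H$ is symmetric, positive, and at most $G(x-x')$.

### 2.1 Symmetry

We use moving planes in integral form, as in [8]. This allows nonlinearities that are not Lipschitz at $0$.

**Lemma 3.** *Assume (C), and let $\mathbf u$ be an exponentially decaying positive solution of (4). Put*

$$E_H=\{x\in H:\ u_i(x)>\bar u_i(x)\text{ for some }i\}.$$

*Suppose there is a bounded function $\omega\ge0$, tending to $0$ at infinity, such that $\|T(\omega1_{E_H})\|_\infty\ge1$ whenever $E_H\ne\emptyset$. Then all the $u_i$ are radial and nonincreasing about a common point.*

*Proof.* Fix a unit vector $e$. Let $H_t=\{x\cdot e>t\}$ and $E_t=E_{H_t}$. For large $t$ we have $\sup_{H_t}\omega<1$, so $E_t=\emptyset$. Let $t_0$ be the infimum of those $t$ for which $E_{t'}=\emptyset$ for all $t'\ge t$. Positivity and decay give $t_0>-\infty$, and continuity gives $E_{t_0}=\emptyset$.

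On $H=H_{t_0}$ we have $\bar u_i-u_i=T_H(f_i(\bar{\mathbf u})-f_i(\mathbf u))$, with nonnegative integrand. By (C), these differences either all vanish identically or are all positive in $H$.

In the second case, $|E_t\cap B_R|\to0$ as $t\to t_0$, for every $R$. Since $G\in L^1$ and $\omega\to0$ at infinity, $\|T(\omega1_{E_t})\|_\infty\to0$. So $E_t=\emptyset$ for $t$ near $t_0$, contradicting the definition of $t_0$.

Thus $\mathbf u$ is symmetric about $\partial H_{t_0}$ and nonincreasing in the direction $e$ on $H_{t_0}$. This hyperplane contains the barycentre of $u_1$, and $e$ is arbitrary. ∎

### 2.2 Profiles

We regard smooth radial functions as smooth even functions of $r$. On such functions define

$$D=\frac1r\frac d{dr},\qquad L=\frac{d^2}{dr^2}+\frac{N+1}r\frac d{dr},$$

extended continuously to $r=0$. For smooth even $h$ and any $r_0\geq0$,

$$h\ge0,\quad h(r_0)=0\quad\Longrightarrow\quad h'(r_0)=0,\quad Lh(r_0)\ge0. \tag{5}$$

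At the origin this holds because $Lh(0)=(N+2)h''(0)$.

For a smooth positive radial function $w$, put

$$z=-\frac{w'}w,\qquad \phi=\frac zr,\qquad W=\frac{(1-\Delta)w}{w}.$$

Then $\phi$ and $W$ are smooth and even, and

$$W=1+z'+k\phi-z^2,\qquad DW=L\phi-2\phi z'. \tag{6}$$

We call $w$ a *profile of rate* $\ell>0$ if $\phi>0$ on $[0,\infty)$ and $z\to\ell$ at infinity.

**Lemma 4.** *Let $w$ and $(1-\Delta)w$ be smooth, positive, radial and nonincreasing, with $w\to0$. Suppose $W\to1-\ell^2$, where $0<\ell\le1$. Then $w$ is a profile of rate $\ell$, and $z'\to0$.*

*Proof.* In $\{x_1>0\}$, the function $-\partial_1w$ is a nonnegative, nontrivial supersolution for $1-\Delta$. The strong maximum principle and Hopf's lemma give $w'<0$ for $r>0$ and $w''(0)<0$. So $\phi>0$.

By (6), $z'=z^2-kz/r-\ell^2+o(1)$. Fix $\varepsilon\in(0,\ell)$ and take $r$ large. If $z\ge\ell+\varepsilon$, then $z'\ge cz^2$, which forces blow-up at a finite radius. If $z\le\ell-\varepsilon$, then $z'\le-c$, which forces $z$ to reach $0$. Both are impossible. Hence $z\to\ell$, and then $z'\to0$. ∎

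### 2.3 Sweeping by dilations

For $\lambda\ge1$ write $\phi^\lambda(r)=\lambda^2\phi(\lambda r)$, $z^\lambda=r\phi^\lambda$ and $W^\lambda(r)=\lambda^2W(\lambda r)$. Then

$$W^\lambda=\lambda^2+(z^\lambda)'+k\phi^\lambda-(z^\lambda)^2,\qquad DW^\lambda=L\phi^\lambda-2\phi^\lambda(z^\lambda)'. \tag{7}$$

The next lemma is a form of Serrin's sweeping principle.

**Lemma 5.** *Let $(w_i,\tilde w_i)$ be finitely many pairs of profiles, the two members of each pair having the same rate. Then one of the following holds.*

*(a) $\phi_i^\lambda\ge\tilde\phi_i$ for all $i$ and all $\lambda\ge1$.*

*(b) There are $\lambda>1$, an index $j$ and a point $r_0\ge0$ such that $\phi_i^\lambda\ge\tilde\phi_i$ for all $i$, and at $r_0$*

$$\phi_j^\lambda=\tilde\phi_j,\qquad W_j^\lambda=\tilde W_j+\lambda^2-1,\qquad DW_j^\lambda\ge D\tilde W_j.$$

*Proof.* The quotient $Q_i(\lambda,r)=\phi_i^\lambda(r)/\tilde\phi_i(r)$ is continuous on $[1,\infty)\times[0,\infty]$, with $Q_i(\lambda,\infty)=\lambda$. Since $\phi_i,\tilde\phi_i\asymp(1+r)^{-1}$, we have $Q_i\ge c\lambda$. So $Q(\lambda)=\min_{i,r}Q_i(\lambda,r)$ is continuous and tends to infinity with $\lambda$.

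If (a) fails, then $Q(\lambda)=1$ for some $\lambda>1$. This minimum is attained at some index $j$ and some finite $r_0$. Apply (5) to $\phi_j^\lambda-\tilde\phi_j$, and compare (6) with (7). ∎

## 3. Proof of Theorem 2

The listed functions are clearly solutions. Let $\mathbf u$ be any positive solution.

**Decay.** By monotonicity and homogeneity, $f_i(\mathbf u)\le CS^\nu$, where $S=\sum_iu_i$. So $-\Delta S+S\le CS^\nu$, and comparison outside a large ball gives $S=O(e^{-\delta|x|})$ for every $\delta<1$. By (G2),

$$\omega:=\nu\max_{i,j}\frac{f_i(\mathbf u)}{u_j}\to0\quad\text{at infinity}.$$

**Symmetry.** On a half-space $H$, put $h=\max_j(u_j-\bar u_j)_+$ and $\theta=\min\{1,\min_j\bar u_j/u_j\}$. Since $\bar{\mathbf u}\ge\theta\mathbf u$,

$$f_i(\mathbf u)-f_i(\bar{\mathbf u})\le(1-\theta^\nu)f_i(\mathbf u)\le\nu(1-\theta)f_i(\mathbf u)\le\omega h.$$

Hence $h\le\|h\|_\infty T(\omega1_{E_H})$, and Lemma 3 applies. After a translation, Lemma 4 shows that each $u_i$ is a profile of rate $1$.

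**Synchronization.** Here $W_i=f_i(\mathbf u)/u_i$. Put $b_{il}=u_l\,\partial_lf_i(\mathbf u)/u_i\ge0$. Differentiation and Euler's identity give

$$DW_i=\phi_iW_i-\sum_lb_{il}\phi_l,\qquad \sum_lb_{il}=\nu W_i. \tag{8}$$

The dilated quantities satisfy the same relations, with coefficients $\lambda^2b_{il}(\lambda r)$.

Apply Lemma 5 to all $K^2$ pairs $(u_j,u_i)$. Suppose (b) holds, with $\phi_j^\lambda(r_0)=\phi_i(r_0)=:t>0$. Then $\phi_l^\lambda(r_0)\ge t\ge\phi_l(r_0)$ for every $l$. By (8), at $r_0$,

$$DW_j^\lambda\le-(\nu-1)tW_j^\lambda<-(\nu-1)tW_i\le DW_i.$$

This contradicts (b).

So (a) holds, and taking $\lambda=1$ shows that all the $\phi_i$ coincide. The components are therefore proportional. A constant multiple of $u_1$ solves $-\Delta w+w=w^\nu$, and it equals $w$ by [14]. Substituting $u_i=c_iw$ in (4) gives $f(c)=c$. ∎

## 4. Symmetry and asymptotics for (1)

From now on, $(u,v)$ is a positive solution of (1). It is smooth by elliptic regularity. We may assume $p\le q$, so that $q>1$. Put

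$$\ell=\min(p,1),\qquad \sigma=q\ell-1>0.$$

For bounded $h\ge0$, write $u^{q-1}h=(u^q)^{1-\ell}\,u^\sigma h$. Hölder's inequality and $v=T(u^q)$ give

$$v^{p-1}T(u^{q-1}h)\le \|v\|_\infty^{p-\ell}\,\Big(T\big[(u^\sigma h)^{1/\ell}\big]\Big)^{\ell}. \tag{9}$$

**Lemma 6.** *Let $h\ge0$ be bounded and continuous, with $h\le C_0\,T\big[v^{p-1}T(u^{q-1}h)\big]$.*

*(i) For every $\delta\in(0,\ell)$, we have $h=O(e^{-\delta|x|})$.*

*(ii) If $h\not\equiv0$, then $\|T(u^{\sigma/\ell}1_{\{h>0\}})\|_\infty\ge c$, where $c>0$ depends only on $C_0$, $p$ and $\|v\|_\infty$.*

*Proof.* By (9), $h\le C\,T\big[(T[(u^\sigma h)^{1/\ell}])^\ell\big]$. Taking suprema gives (ii).

For (i), let $\varrho=e^{-\delta|x|}+\varepsilon$ with $\varepsilon>0$. We have $\varrho(x-x')\le e^{\delta|x'|}\varrho(x)$. So (G1) gives $T\varrho\le C\varrho$ and $T(\varrho^{1/\ell})\le C\varrho^{1/\ell}$.

Let $M=\sup h/\varrho<\infty$. Since $u\to0$, for each $\theta>0$ we have $u^\sigma h\le(\theta M+C_\theta)\varrho$. Hence $M\le C(\theta M+C_\theta)$, where $C$ and $C_\theta$ do not depend on $\varepsilon$, and $C$ does not depend on $\theta$. Choose $\theta=1/(2C)$ and let $\varepsilon\to0$. ∎

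Taking $h=u$ shows that $u=O(e^{-\delta|x|})$ for every $\delta<\ell$. Since $q\ell>1$, (G2) gives $v\asymp\Gamma$ and $u^q/v\to0$.

Next let $h=(u-\bar u)_+1_H$. For $a,b,\gamma>0$ we have $a^\gamma-b^\gamma\le\max(\gamma,1)\,a^{\gamma-1}(a-b)_+$. Therefore

$$(v-\bar v)_+1_H\le q\,T(u^{q-1}h),\qquad h\le\max(p,1)\,T\big[v^{p-1}(v-\bar v)_+1_H\big].$$

If $E_H\ne\emptyset$, the first inequality shows that $h\not\equiv0$. By Lemma 6(ii), Lemma 3 applies with $\omega=c^{-1}u^{\sigma/\ell}$. After a translation, $u$ and $v$ are radial and nonincreasing.

Define

$$z=-\frac{u'}u=r\phi,\qquad y=-\frac{v'}v=r\psi,\qquad W_1=\frac{v^p}u,\qquad W_2=\frac{u^q}v.$$

Since $W_2\to0$, Lemma 4 shows that $v$ is a profile of rate $1$. Now

$$\frac1{W_1(r)}=\int G(x)\left(\frac{v(re_1-x)}{v(re_1)}\right)^pdx.$$

Because $y\to1$, the integrand converges to $G(x)e^{px_1}$, and it is at most $C_\gamma G(x)e^{\gamma|x|}$ for every $\gamma>p$. Use dominated convergence if $p<1$ and Fatou's lemma if $p\ge1$. In both cases (G1) gives $W_1\to1-\ell^2$. So $u$ is a profile of rate $\ell$.

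In summary, $\phi,\psi>0$ on $[0,\infty)$, and as $r\to\infty$,

$$z\to\ell,\qquad y\to1,\qquad z',y'\to0,\qquad W_1\to1-\ell^2,\qquad W_2\to0. \tag{10}$$

Differentiating $W_1$ and $W_2$ and using (6) gives the basic system

$$\begin{aligned}DW_1&=L\phi-2\phi z'=-(p\psi-\phi)W_1,\\ DW_2&=L\psi-2\psi y'=-(q\phi-\psi)W_2.\end{aligned} \tag{11}$$

## 5. The dominance inequalities

**Proposition 7.** *On $[0,\infty)$ we have $p\psi>\phi$ and $q\phi>\psi$.*

*Proof.* The proof has four steps.

**Step 1: $\phi$ and $\psi$ are nonincreasing.** This says that $\log u$ and $\log v$ are convex in $r^2$. It was suggested by the complete monotonicity in $r^2$ found in [7] for the quadratic system.

Let $g=\phi'/\phi=z'/z-1/r$ and $\hat g=\psi'/\psi$. Both vanish at $0$, and by (10) both tend to $0$ at infinity. Suppose $\max(g,\hat g)$ is positive somewhere. Then it attains its maximum at some $r_0>0$.

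The two cases are symmetric, so suppose the maximum is $g(r_0)$. At $r_0$ we then have $g>0$, $g\ge\hat g$, $g'=0$ and $g''\le0$.

Put $R=p\psi/\phi$. Divide the first line of (11) by $\phi$, and use $z'=\phi+zg$:

$$g'+g^2+\frac{N+1}rg-2\phi-2zg=(1-R)W_1.$$

We have $R'=R(\hat g-g)$ and $W_1'=z(1-R)W_1$. Differentiating at $r_0$ therefore gives

$$g''-\frac{N+1}{r^2}g-4\phi g-2zg^2=R(g-\hat g)W_1+z(1-R)^2W_1.$$

The left side is negative and the right side is nonnegative, a contradiction.

**Step 2: a pointwise Pohozaev inequality.** Put

$$A=\frac1{p+1},\qquad B=\frac1{q+1},\qquad s=A+B,\qquad m=\frac{2k}{1+s}.$$

By (2), $s<1$ and $k\le m<N$. We claim that

$$Az'+By'\ge Az^2+By^2-zy\quad\text{on }[0,\infty). \tag{12}$$

We use the Pohozaev function for Hamiltonian systems [15], with a weight of the kind used for scalar equations in [13, 16]. Let

$$E=u'v'-uv+Av^{p+1}+Bu^{q+1},\qquad F=Au'v+Buv',\qquad P=r^mE+mr^{m-1}F.$$

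From (1),

$$E'=-\frac{2k}ru'v',\qquad F'=s(u'v'+uv)-\frac krF-Av^{p+1}-Bu^{q+1}.$$

Since $m(1+s)=2k$ and $F=-ruv(A\phi+B\psi)$, it follows that

$$P'=m\,r^{m-1}uv\,\big[(N-m)(A\phi+B\psi)-(1-s)\big].$$

By exponential decay, $P\to0$ at infinity. If $N=1$, then $m=0$ and $P\equiv0$. If $N\ge2$, then $P(0)=0$, and the bracket is nonincreasing by Step 1. So $P'$ can change sign only from positive to negative. In both cases $P\ge0$.

By (6),

$$\begin{aligned}\frac P{r^muv}&=zy-1+AW_1+BW_2-m(A\phi+B\psi)\\&=Az'+By'+zy-Az^2-By^2-(1-s)-(m-k)(A\phi+B\psi).\end{aligned}$$

This proves (12) for $r>0$, and hence at $r=0$ by continuity.

**Step 3: $\phi\le\psi\le\kappa\phi$, where $\kappa=A/B=(q+1)/(p+1)$.** Note that $pq>1$ gives $1/p<\kappa<q$.

Suppose $\psi/\phi$ attains a global maximum $t$ at some $r_0\ge0$. Apply (5) to $t\phi-\psi$. At $r_0$ we get $y=tz$, $y'=tz'$ and $L\psi\le tL\phi$. By (11), the last inequality reads

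$$(t-q)W_2+t(pt-1)W_1+2t(t-1)z'\le0. \tag{13}$$

By (6), $tW_1=W_2+(t-1)(1+tz^2)$ at $r_0$. So (13) becomes

$$\big[(p+1)t-(q+1)\big]W_2+(t-1)(pt-1)+t(t-1)\big[(pt-1)z^2+2z'\big]\le0. \tag{14}$$

Suppose $t>\max(1,\kappa)$. Then the first two terms of (14) are positive. At $r_0$, inequality (12) says $(A+Bt)z'\ge(A+Bt^2-t)z^2$. Using $pA=1-A$, we obtain

$$\begin{aligned}(A+Bt)\big[(pt-1)z^2+2z'\big]&\ge\big[(pt-1)(A+Bt)+2(A+Bt^2-t)\big]z^2\\&=(Bt-A)\big((p+2)t-1\big)z^2\ \ge0.\end{aligned}$$

So the third term of (14) is nonnegative, a contradiction.

Thus an attained global maximum of $\psi/\phi$ is at most $\max(1,\kappa)$. This computation did not use $p\le q$. Exchanging $(u,p)$ with $(v,q)$ shows that an attained global maximum of $\phi/\psi$ is at most $\max(1,1/\kappa)$.

Since $p\le q$, we have $\kappa\ge1$. At infinity, $\psi/\phi\to1/\ell\le\kappa$ and $\phi/\psi\to\ell\le1$. Hence $\phi\le\psi\le\kappa\phi$.

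This gives $q\phi>\psi$ in all cases, and $p\psi>\phi$ when $p>1$.

**Step 4: $p\psi>\phi$ when $p\le1$.** Suppose $\phi/\psi\ge p$ somewhere. Since $\phi/\psi\to p$ at infinity, this ratio attains a global maximum $\tau$ at some $r_0\geq0$. By Step 3, $p\le\tau\le1$. Put $\mu=q\tau>1$.

The exchanged version of (13) is

$$(\tau-p)W_1+\tau(\mu-1)W_2+2\tau(\tau-1)y'\le0.$$

It implies

$$(\mu-1)W_2\le2(1-\tau)y'\quad\text{at }r_0. \tag{15}$$

Now consider

$$J=v^2\Big(y'-\frac{\mu-1}{\mu+1}W_2\Big).$$

By (6) and (11), $y''-2yy'=W_2'-k\psi'$ and $W_2'=(y-qz)W_2$. Therefore

$$\frac{J'}{v^2}=-k\psi'+\frac{2q}{\mu+1}(\tau y-z)W_2\ge0,$$

by Step 1 and the definition of $\tau$. Since $J\to0$ at infinity, $J\le0$. Hence

$$2(1-\tau)y'\le\frac{2(1-\tau)}{\mu+1}(\mu-1)W_2<(\mu-1)W_2,$$

which contradicts (15). ∎

## 6. Uniqueness: proof of Theorem 1(i)

Let $(u,v)$ and $(\tilde u,\tilde v)$ be positive solutions, both centred at the origin. Apply Lemma 5 to the pairs $(u,\tilde u)$ and $(v,\tilde v)$.

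Suppose (b) holds with contact in the first pair. At $r_0$, Proposition 7 and (b) give

$$p\psi^\lambda-\phi^\lambda\ge p\tilde\psi-\tilde\phi>0,\qquad W_1^\lambda>\tilde W_1>0.$$

By (11) and its dilation,

$$DW_1^\lambda=-(p\psi^\lambda-\phi^\lambda)W_1^\lambda<-(p\tilde\psi-\tilde\phi)\tilde W_1=D\tilde W_1.$$

This contradicts (b). Contact in the second pair is excluded in the same way, using $q\tilde\phi>\tilde\psi$. Therefore

$$\phi^\lambda\ge\tilde\phi,\qquad\psi^\lambda\ge\tilde\psi\qquad\text{for all }\lambda\ge1. \tag{16}$$

Take $\lambda=1$ and exchange the two solutions. This gives $\phi=\tilde\phi$ and $\psi=\tilde\psi$, so $\tilde u=c_1u$ and $\tilde v=c_2v$ for positive constants $c_1,c_2$. By (1), $c_1=c_2^p$ and $c_2=c_1^q$. Since $pq\ne1$, we get $c_1=c_2=1$. ∎

## 7. Nondegeneracy: proof of Theorem 1(ii)

Let $(\xi,\eta)$ be a bounded solution of (3). Write $a=pv^{p-1}$ and $b=qu^{q-1}$.

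By (G3), $\eta=T(b\xi)$. By (9), $a\eta$ is bounded, so $\xi=T(a\eta)$. Lemma 6(i) applies to $|\xi|$, and it gives $b\xi=O(e^{-\gamma|x|})$ for some $\gamma>1$. By (G2) and $u=T(v^p)$,

$$|\eta|\le Cv,\qquad|\xi|\le Cu. \tag{17}$$

The pairs $(\partial_ju,\partial_jv)$ are bounded solutions of (3), and $u''(0)\ne0$. After subtracting a combination of them, we may assume $\nabla\xi(0)=0$. We must show that $\xi=\eta=0$.

**Step 1: $\xi$ and $\eta$ are radial.** Let $H=\{x\cdot e>0\}$, and put

$$\xi_o=\xi-\bar\xi,\qquad\eta_o=\eta-\bar\eta,\qquad U=-\partial_eu,\qquad V=-\partial_ev.$$

On $H$ we have $U,V>0$ and

$$U=T_H(aV),\qquad V=T_H(bU),\qquad \xi_o=T_H(a\eta_o),\qquad\eta_o=T_H(b\xi_o).$$

By the symmetry of $T_H$,

$$\int_HbU|\xi_o|\le\int_HbU\,T_H(a|\eta_o|)=\int_HaV|\eta_o|\le\int_HaV\,T_H(b|\xi_o|)=\int_HbU|\xi_o|<\infty.$$

Equality holds throughout, so $|T_H(b\xi_o)|=T_H(b|\xi_o|)$. Thus $\xi_o$ has one sign in $H$, say $\xi_o\ge0$.

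Then $\eta_o\ge0$ and $(1-\Delta)\xi_o\ge0$ in $H$. Since $\xi_o(0)=0$ and $\nabla\xi_o(0)=0$, the strong maximum principle and Hopf's lemma force $\xi_o\equiv0$. Hence $\eta_o\equiv0$ as well. As $e$ is arbitrary, $\xi$ and $\eta$ are radial.

**Step 2: the linearized system for the logarithmic derivatives.** By (17), $X=\xi/u$ and $Y=\eta/v$ are bounded. They satisfy

$$\begin{aligned}-X''-(k/r-2z)X'&=W_1(pY-X),\\ -Y''-(k/r-2y)Y'&=W_2(qX-Y).\end{aligned} \tag{18}$$

Let $r_n\to\infty$. By (10), a subsequence of $(X,Y)(r_n+\cdot)$ converges in $C^1_{\rm loc}(\mathbb R)$ to a bounded solution of

$$-X''+2\ell X'=(1-\ell^2)(pY-X),\qquad -Y''+2Y'=0.$$

The second equation forces the limit of $Y$ to be constant. The first has the real characteristic roots $\ell\pm1$, so the limit of $X$ is constant too. Therefore $X',Y'\to0$ at infinity.

For smooth even functions $\alpha,\beta$, define

$$M_1\alpha=r\alpha'+(N-2rz)\alpha,\qquad M_2\beta=r\beta'+(N-2ry)\beta,$$

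$$\mathcal L_1(\alpha,\beta)=-D\Big(\frac{M_1\alpha}{W_1}\Big)+\alpha-p\beta,\qquad \mathcal L_2(\alpha,\beta)=-D\Big(\frac{M_2\beta}{W_2}\Big)+\beta-q\alpha.$$

Put $\alpha_0=-DX$ and $\beta_0=-DY$. The left sides of (18) are $M_1\alpha_0$ and $M_2\beta_0$. Dividing by $W_1$ and $W_2$ and applying $D$, we get

$$\mathcal L_1(\alpha_0,\beta_0)=\mathcal L_2(\alpha_0,\beta_0)=0,\qquad r\alpha_0,\ r\beta_0\to0. \tag{19}$$

These operators have the following property.

**(S)** *If $\alpha,\beta\ge0$ and $\mathcal L_1(\alpha,\beta),\mathcal L_2(\alpha,\beta)>0$ on $[0,\infty)$, then $\alpha,\beta>0$ on $[0,\infty)$.*

Indeed, suppose $\alpha(r_0)=0$. By (5), $M_1\alpha=0$ and $DM_1\alpha=L\alpha\ge0$ at $r_0$. Then $\mathcal L_1(\alpha,\beta)=-L\alpha/W_1-p\beta\le0$ there, a contradiction. The argument for $\beta$ is the same.

**Step 3: a strict supersolution.** Let

$$\Phi=\partial_\lambda\phi^\lambda\big|_{\lambda=1}=D(r^2\phi)=\phi+z',\qquad \Psi=\partial_\lambda\psi^\lambda\big|_{\lambda=1}=D(r^2\psi)=\psi+y'.$$

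Inequality (16) with $(\tilde u,\tilde v)=(u,v)$ shows that $\Phi,\Psi\ge0$.

Differentiating (7) at $\lambda=1$ gives $2W_1+rW_1'=2+M_1\Phi$. By (11),

$$\frac{M_1\Phi}{W_1}=2-\frac2{W_1}+r^2(\phi-p\psi).$$

Applying $D$, and doing the same for $\Psi$, we find

$$\mathcal L_1(\Phi,\Psi)=\frac{2(p\psi-\phi)}{W_1},\qquad\mathcal L_2(\Phi,\Psi)=\frac{2(q\phi-\psi)}{W_2}. \tag{20}$$

Both are positive by Proposition 7. By (S), $\Phi,\Psi>0$.

We also need a lower bound at infinity. Since $W_1'\le0$, (6) gives

$$(u^2z')'=u^2(W_1'-k\phi')\le-ku^2\phi'.$$

Integrating from $r$ to infinity,

$$z'(r)\ge\frac k{u(r)^2}\int_r^\infty u^2\phi'.$$

By (10), $r\phi'=z'-\phi\to0$, and $\int_r^\infty u^2\le Cu(r)^2$ for large $r$. Hence $\liminf rz'\ge0$, and so $\liminf r\Phi\ge\ell$. In the same way, $\liminf r\Psi\ge1$.

**Step 4: conclusion.** By (19) and Step 3, the continuous functions $|\alpha_0|/\Phi$ and $|\beta_0|/\Psi$ tend to $0$ at infinity. Let $t$ be the larger of their suprema.

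Suppose $t>0$. Then $t$ is attained. So for one choice of sign, the pair $t(\Phi,\Psi)\pm(\alpha_0,\beta_0)$ is nonnegative and has a component that vanishes somewhere. By (19) and (20), this contradicts (S).

Thus $\alpha_0=\beta_0=0$, and $X$ and $Y$ are constant. By (18), $X=pY$ and $Y=qX$. Since $pq\ne1$, we conclude that $X=Y=0$. ∎
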